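\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\Pred}{P_{\mathrm{red}}}
\newcommand{\Pblue}{P_{\mathrm{blue}}}

\title{New lower bounds for Property B\\ in uniform and non-uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We improve the lower bounds in two classical problems of Erd\H{o}s on hypergraph $2$-coloring. First, every $n$-uniform hypergraph with at most $c\sqrt n\,2^n$ edges is $2$-colorable. This removes the logarithm from the bound $\Omega(\sqrt{n/\log n}\,2^n)$ proved by Radhakrishnan and Srinivasan in 2000. Second, every hypergraph whose edges have size at least $n$ and satisfy $\sum_f 2^{-|f|}\le c\,n^{3/8}$ is $2$-colorable. The best previous bound, due to Duraj, Gutowski and Kozik, was $c\log n$.
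\end{abstract}

\section{Introduction}

All hypergraphs are finite, have nonempty edges, and are identified with their edge sets. A hypergraph is \emph{$2$-colorable}, or has \emph{Property B}, if its vertices can be colored red and blue with no monochromatic edge.

Lov\'asz observed that a hypergraph without Property B has two edges meeting in exactly one vertex. Ferber and Shapira \cite{FS}, building on Pluh\'ar \cite{P}, determined the minimum number of such pairs in the uniform case. The question behind that work is how many \emph{edges} such a hypergraph must have. It has two classical forms.

\paragraph{The uniform problem.}
Let $m(n)$ be the least number of edges in an $n$-uniform hypergraph that is not $2$-colorable. Erd\H{o}s \cite{E63,E64} proved $2^{n-1}\le m(n)=O(n^22^n)$. Beck \cite{B} raised the lower bound to $n^{1/3-o(1)}2^n$. In 2000, Radhakrishnan and Srinivasan \cite{RS} proved
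\[
m(n)=\Omega\bigl(\sqrt{n/\log n}\;2^n\bigr).
\]
Cherkashin and Kozik \cite{CK} gave a simpler proof. To our knowledge, the order of this bound has not been improved before.

\begin{theorem}\label{thm:uniform}
There is an absolute constant $c>0$ such that every $n$-uniform hypergraph with at most $c\sqrt n\,2^n$ edges is $2$-colorable. Thus $m(n)=\Omega(\sqrt n\,2^n)$.
\end{theorem}

\paragraph{The non-uniform problem.}
Let $q(n)$ be the infimum of $\sum_{f\in H}2^{-|f|}$ over all non-$2$-colorable $H$ whose edges have size \emph{at least} $n$. Erd\H{o}s \cite{E63} and Erd\H{o}s and Lov\'asz \cite{EL} asked whether $q(n)\to\infty$. Beck \cite{B} proved $q(n)=\Omega(\log^* n)$ in 1978. Duraj, Gutowski and Kozik \cite{DGK} proved $q(n)=\Omega(\log n)$ in 2018, and this has remained the best lower bound (see \cite{RK}). Stronger bounds were known only under additional hypotheses, such as restrictions on how the edge sizes vary \cite{DGK,RS21}. The best upper bound is $O(n^2)$, from the uniform case. We show that $q(n)$ grows polynomially.

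\begin{theorem}\label{thm:nonuniform}
There is an absolute constant $c>0$ such that every hypergraph $H$ with
\[
\sum_{f\in H}2^{-|f|}\,|f|^{-3/8}\le c
\]
is $2$-colorable. In particular $q(n)=\Omega(n^{3/8})$, and so $q(n)=n^{\Theta(1)}$.
\end{theorem}

We have not optimized the constants, which are very small. Neither theorem meets the upper bound, and the suggestion of Erd\H{o}s and Lov\'asz \cite{EL} that $m(n)$ has order $n2^n$ remains open.

The two proofs are independent. The only outside result we use is Harris's inequality \cite{H}: increasing events determined by independent real random variables are positively correlated.

\section{Uniform hypergraphs}

We use random recoloring, as in \cite{B,RS}. Start with a random coloring, let the vertices ring at random times, and flip the first vertex to ring in each monochromatic edge. An edge $f$ can then become blue only if all its red vertices are flipped. With $k2^n$ edges, the usual analysis bounds the failure probability by $O(k^2/n)$ for each unit of time, and about $\log k$ units are needed.

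We show that this sum over time converges unless the red edges responsible for the flips in $f$ are nearly identical. Nearly identical edges are better destroyed by flipping a common vertex. We therefore pause the clocks of the vertices outside their common part. Each edge has few such vertices, so the pauses cost only a constant factor.

Throughout this section $n$ is large, and
\[
T=\tfrac23\ln n,\qquad \beta=e^{-65},\qquad d(g,g')=|g\setminus g'|/n .
\]
The function $d$ is a metric on $n$-element sets.

\subsection{An integral estimate}

Give each vertex $u$ an independent exponential variable $\zeta_u$ of rate $1/n$. An $n$-set is \emph{clear at $s$} if $\zeta_u>s$ for all its vertices $u$. This has probability $e^{-s}$. For a finite family $\cA$ of $n$-sets, let $p_\cA(s,t,\delta)$ be the probability that
\begin{equation}\label{eq:event}
\begin{gathered}
\text{two members of $\cA$ at distance greater than $\delta$ are clear at $s$,}\\
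\text{and some member of $\cA$ is clear at $s+t$.}
\end{gathered}
\end{equation}
Define
\[
h_\cA(s)=\sum_{i\ge0}\int_0^\infty p_\cA\bigl(s,\max\{w,8i\},2^{-i-1}\bigr)\,dw .
\]

\begin{lemma}\label{lem:integral}
$\displaystyle\int_0^\infty e^s h_\cA(s)\,ds\le200\,|\cA|$.
\end{lemma}

\begin{proof}
Let $\cA(s)$ consist of the members that are clear at $s$. Put $\gamma(s)=1-|\bigcap\cA(s)|/n$ if $\cA(s)\neq\emptyset$, and $\gamma(s)=0$ otherwise. Then $\cA(s)$ is a Markov chain which, while nonempty, jumps to $\emptyset$ at rate $1-\gamma(s)$. Hence
\[
\frac{d}{ds}\Bigl(e^s\,\PP(\cA(s)\ne\emptyset)\Bigr)=e^s\,\EE\gamma(s).
\]
The union bound gives $e^s\,\PP(\cA(s)\ne\emptyset)\le|\cA|$, so
\begin{equation}\label{eq:gamma}
\int_0^\infty e^s\,\EE\gamma(s)\,ds\le|\cA|.
\end{equation}

The event \eqref{eq:event} implies $\gamma(s)>\delta$. If $\cA(s+t/2)$ is nonempty and $\gamma(s+t/2)\le1/2$, then its members have at least $n/2$ common vertices. In that case the conditional probability of $\cA(s+t)\ne\emptyset$ is at most $e^{-t/4}$. Therefore
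\[
p_\cA(s,t,\delta)\le\PP\bigl(\gamma(s+t/2)>1/2\bigr)+e^{-t/4}\,\PP\bigl(\gamma(s)>\delta\bigr).
\]
For $0<\delta\le1$, Markov's inequality and \eqref{eq:gamma} now give
\[
\int_0^\infty e^sp_\cA(s,t,\delta)\,ds\le\bigl(2e^{-t/2}+e^{-t/4}/\delta\bigr)|\cA|\le 3e^{-t/4}|\cA|/\delta .
\]
Since $\max\{w,8i\}/4\ge w/8+i$, the integral in the lemma is at most
\[
3|\cA|\sum_{i\ge0}2^{i+1}e^{-i}\int_0^\infty e^{-w/8}\,dw=\frac{48\,|\cA|}{1-2/e}\le200\,|\cA|.\qedhere
\]
\end{proof}

\subsection{The selection process}

Let $\cR$ be an $n$-uniform hypergraph. We define a random set $U$ of \emph{selected} vertices.

Each vertex $u$ has an independent exponential variable $\xi_u$ of rate $1/n$. It also has a clock, which starts at $0$ and runs at unit speed except when paused. The vertex \emph{rings} when its clock first shows $\xi_u$. An edge is \emph{live} until one of its vertices rings. By \emph{live at $s$} we mean that none of its vertices has rung strictly before time $s$. A vertex is selected if it rings at a time $s\le T$ and belongs to an edge that is live at $s$.

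It remains to specify the pauses. For an integer $i$ with $1\le i\le\log_2n$, call a vertex \emph{$i$-tight} if it lies in a live edge and any two live edges through it are at distance at most $2^{-i}$. Such a vertex stays $i$-tight as long as it lies in a live edge. At time $0$, and immediately after every ring, we perform the following \emph{update} for each $i$.

\begin{enumerate}
\item While there is a live edge that has more than $3\cdot2^{-i}n$ $i$-tight vertices and is at distance greater than $3\cdot2^{-i}$ from every existing \emph{$i$-center}, declare the first such edge (in a fixed order) an $i$-center. Initially there are no centers, and a center remains a center forever.
\item Consider each vertex $v$ that is $i$-tight for the first time. Call it \emph{$i$-exempt} if some $i$-center contains $v$ and is within distance $2^{-i}$ of every live edge through $v$. If $v$ is not $i$-exempt, pause its clock for the next $8i$ units of time.
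\end{enumerate}
Pauses for different $i$ may overlap. A clock runs only when none of its pauses is in force.

\begin{lemma}\label{lem:pauses}
The following hold in every run of the process.
\begin{enumerate}
\item[(i)] If $g$ is live at $s$, then the times spent paused before $s$ by the vertices of $g$ sum to at most $64n$.
\item[(ii)] Suppose no edge of $\cR$ contains both $v$ and $v'$. Suppose that at some update both vertices lie in live edges, and all live edges meeting $\{v,v'\}$ are within distance $2^{-i}$ of one another, where $1\le i\le\log_2n$. Then, by the end of that update, a pause of length $8i$ has begun at $v$ or at $v'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $z$ be an $i$-center, and let $g'$ be any edge that was live when $z$ was declared. We claim that
\begin{equation}\label{eq:gap}
d(z,g')\le3\cdot2^{-i}\quad\Longrightarrow\quad d(z,g')\le2^{-i}.
\end{equation}
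Indeed, $g'$ then contains one of the vertices of $z$ that were $i$-tight when $z$ was declared, and both edges were live at that moment.

We show that at most $4\cdot2^{-i}n$ vertices of $g$ receive a pause of length $8i$ while $g$ is live. This is immediate unless, at some update, $g$ is live and has more than $3\cdot2^{-i}n$ $i$-tight vertices. Consider the first such update. At most $3\cdot2^{-i}n$ vertices of $g$ received this pause earlier. After step 1 there is an $i$-center $z$ with $d(z,g)\le3\cdot2^{-i}$, so $d(z,g)\le2^{-i}$ by \eqref{eq:gap}.

Suppose that $v\in g\cap z$ becomes $i$-tight at this update or a later one, while $g$ is live. Every live edge through $v$ is within $2^{-i}$ of $g$, hence within $2\cdot2^{-i}$ of $z$, hence within $2^{-i}$ of $z$ by \eqref{eq:gap}. So $v$ is $i$-exempt. Thus at most $|g\setminus z|\le2^{-i}n$ further vertices receive the pause. The total paused time is therefore at most $\sum_{i\ge1}8i\cdot4\cdot2^{-i}n=64n$.

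(ii) Both vertices are $i$-tight. If neither has received the pause, then both were $i$-exempt, by way of $i$-centers $z\ni v$ and $z'\ni v'$. Take edges $g\ni v$ and $g'\ni v'$ that are live at the current update. They were also live at all earlier updates, so
\[
d(z,z')\le d(z,g)+d(g,g')+d(g',z')\le3\cdot2^{-i}.
\]
By step 1 we get $z=z'$. This edge contains both $v$ and $v'$, a contradiction.
\end{proof}

Write $\cR_v$ for the set of edges of $\cR$ through $v$. Call a vertex set $S$ \emph{sparse} if every edge of $\cR$ contains at most one vertex of $S$.

\begin{lemma}\label{lem:select}
The selected set $U$ has the following properties.
\begin{enumerate}
\item[(a)] $\PP(S\subseteq U)\le(T/n)^{|S|}$ for every vertex set $S$.
\item[(b)] $\PP(g\cap U=\emptyset)\le\beta^{-1}e^{-T}$ for every $g\in\cR$.
\item[(c)] $\PP(v\in U)\le\beta^{-1}|\cR_v|/n$ for every vertex $v$.
\item[(d)] If $S$ is sparse and $|S|\ge2$, then
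\[
\PP(S\subseteq U)\le\frac{\beta^{-3}}{n^2}\sum_{(v,v')}\int_0^\infty(s/n)^{|S|-2}\,h_{\cR_v\cup\cR_{v'}}(s)\,ds,
\]
where the sum is over ordered pairs of distinct vertices of $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
A selected vertex $u$ has $\xi_u\le T$. This gives (a).

For the other parts, fix a sparse set $S$ and condition on positive values of $\xi_u$, $u\in S$. Put $\zeta_u=\xi_u$ for $u\notin S$. For $u\in S$, let $\zeta_u$ be a fresh independent exponential variable of rate $1/n$. Define clear sets using these $\zeta_u$. Their joint law is that of the previous subsection and does not depend on the conditioning.

Let $\cF_s$ be the history of the process strictly before time $s$. This history determines all clock readings at time $s$. For each $u\notin S$, it either determines $\xi_u$ or says that $\xi_u$ is at least the reading of the clock of $u$. So the $\zeta_u$ remain independent given $\cF_s$. By memorylessness, Lemma~\ref{lem:pauses}(i) and the sparseness of $S$,
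\begin{equation}\label{eq:compare}
\PP(g\text{ is clear at }s\mid\cF_s)\ge e^{-64}e^{-T/n}\ge\beta
\qquad\text{whenever $g$ is live at $s\le T$.}
\end{equation}
In particular, any given edge is live at $s\le T$ with probability at most $\beta^{-1}e^{-s}$.

Taking $S=\emptyset$ and $s=T$ gives (b). For (c), take $S=\{v\}$. If $\xi_v=s$ and $v$ is selected, then some edge of $\cR_v$ is live at $s$. The density of $\xi_v$ is at most $1/n$, so integrating over $s$ gives (c).

We need one more comparison for (d). Fix $\cA\subseteq\cR$, $\delta>0$, and $s,t\ge0$ with $s+t\le T$. Let $\mathcal E$ be the event \eqref{eq:event} with ``live'' in place of ``clear''. We claim that
\begin{equation}\label{eq:compare2}
\PP(\mathcal E)\le\beta^{-3}p_\cA(s,t,\delta).
\end{equation}
Let $N$ be the event that some member of $\cA$ is live at $s+t$, and $N'$ the event that some member is clear at $s+t$. Applying \eqref{eq:compare} at time $s+t$ gives $\PP(N'\mid\cF_s)\ge\beta\,\PP(N\mid\cF_s)$. Now condition on a history $\cF_s$ in which two edges $g,g'\in\cA$ with $d(g,g')>\delta$ are live at $s$. The events ``$g$ is clear at $s$'', ``$g'$ is clear at $s$'' and $N'$ are increasing in the $\zeta_u$. By Harris's inequality and \eqref{eq:compare}, all three hold with conditional probability at least $\beta^3\,\PP(N\mid\cF_s)$. Averaging over these histories proves \eqref{eq:compare2}.

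Now let $|S|\ge2$. Let $\xi_v=s+w$ and $\xi_{v'}=s$ be the largest and second largest of the values $\xi_u$, $u\in S$, and put $\cA=\cR_v\cup\cR_{v'}$. Suppose that $v$ and $v'$ are both selected. Neither rings before time $s$, so each lies in an edge that is live at $s$. These two edges are distinct because $S$ is sparse. Hence the members of $\cA$ that are live at $s$ have diameter in $(2^{-i-1},2^{-i}]$ for some integer $i$ with $0\le i\le\log_2n$.

If $i\ge1$, apply Lemma~\ref{lem:pauses}(ii) to the last update before time $s$. One of $v,v'$ began a pause of length $8i$ while its clock showed less than $s$. That vertex rings no earlier than $s+8i$. Also, $v$ rings no earlier than $s+w$. So for every value of $i$, setting $t=\max\{w,8i\}$, we have $s+t\le T$, and some member of $\cA$ is live at $s+t$.

By \eqref{eq:compare2} with $\delta=2^{-i-1}$, the conditional probability that $S\subseteq U$ is therefore at most
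\[
\beta^{-3}\sum_{i\ge0}p_\cA\bigl(s,\max\{w,8i\},2^{-i-1}\bigr).
\]
The joint density of $(\xi_u)_{u\in S}$ is at most $n^{-|S|}$, and the remaining $|S|-2$ values lie in $[0,s]$. Integrating over all the values and summing over $(v,v')$ gives (d).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:uniform}}

Let $H$ have $k2^n$ edges, where $k\le c\sqrt n$. We may assume that $n$ is large, since finitely many values of $n$ can be covered by decreasing $c$.

Color the vertices independently and uniformly at random. Run the selection process on the hypergraph of all-red edges, and separately on the hypergraph of all-blue edges. Then flip the color of every selected vertex.

By Lemma~\ref{lem:select}(b), the probability that some initially monochromatic edge has no selected vertex is at most $2k\beta^{-1}n^{-2/3}=o(1)$. Outside this event, an edge $f$ can end up blue only if its set $S$ of initially red vertices is nonempty and entirely selected. Call the latter event $\mathcal B_f$.

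To bound $\PP(\mathcal B_f)$, we first reveal the initial colors outside $f$, as in \cite{DGK}. For $v\in f$ put
\[
\cA_v=\{g\in H:\ g\cap f=\{v\},\ g\setminus f\text{ is red}\},\qquad L=\sum_{v\in f}|\cA_v| .
\]
Then $\EE L\le|H|\,2^{1-n}=2k$. Each $S\subseteq f$ is the initial red part of $f$ with conditional probability $2^{-n}$. Given $S$, the hypergraph $\cR$ of all-red edges is determined. Let $\pi(S)$ be the probability that the process run on this $\cR$ selects all of $S$. Thus
\[
\PP(\mathcal B_f)=2^{-n}\,\EE\sum_{\emptyset\ne S\subseteq f}\pi(S).
\]
We split the sum according to whether $S$ is sparse for its own $\cR$.

\emph{Sparse sets.} If $S$ is sparse, then $\cR_v=\cA_v$ for all $v\in S$, and the families $\cA_v$ do not depend on $S$. For fixed distinct $v,v'\in f$,
\[
\sum_{\{v,v'\}\subseteq S\subseteq f}(s/n)^{|S|-2}=(1+s/n)^{n-2}\le e^s .
\]
By Lemma~\ref{lem:select}(c),(d) and Lemma~\ref{lem:integral}, the sparse sets contribute at most
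\[
\frac{\beta^{-1}L}{n}+\frac{\beta^{-3}}{n^2}\sum_{(v,v')}200\bigl(|\cA_v|+|\cA_{v'}|\bigr)\le\frac{401\,\beta^{-3}L}{n},
\]
where $(v,v')$ runs over ordered pairs of distinct vertices of $f$. The expectation of this is at most $802\,\beta^{-3}k/n$.

\emph{Other sets.} If $S$ is not sparse, then there is $g\in H$ (possibly $g=f$) such that $\ell=|g\cap f|\ge2$, the set $g\setminus f$ is red, and $g\cap f\subseteq S$. For fixed $g$, the set $g\setminus f$ is red with probability $2^{\ell-n}$. By Lemma~\ref{lem:select}(a), the sum of $\pi(S)$ over $S\supseteq g\cap f$ is at most $(T/n)^\ell e^T$. So the expected contribution of these sets is at most
\[
k(2T/n)^2e^T=4kT^2n^{-4/3}.
\]

Summing over $f$ and both colors, the final coloring has a monochromatic edge with probability at most
\[
2k\left(\frac{802\,\beta^{-3}k}{n}+\frac{4kT^2}{n^{4/3}}\right)+o(1)\le1604\,\beta^{-3}c^2+o(1).
\]
This is less than $1$ when $c$ is small and $n$ is large. \qed

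\section{Non-uniform hypergraphs}

Here we color the vertices one at a time, deterministically, without ever increasing a potential, in the spirit of Erd\H{o}s and Selfridge \cite{ES}. Their potential counts the edges that can still become monochromatic. Ours follows Lov\'asz's observation and charges such an edge only for meeting edges that can still become monochromatic in the other color.

Every such pair disappears as soon as a common vertex is colored. This gain lets us give an edge with $j$ uncolored vertices a weight of order $2^{-j}j^{-3/8}$ in place of $2^{-j}$. The charge is exponential in the total weight of the opposing edges. This pays for the bias that is needed to destroy heavy edges.

\subsection{The potential}

Fix
\[
\alpha=3/8,\qquad\varepsilon=10^{-3},\qquad\eta=10^{-5},\qquad
a(j)=\Lambda\prod_{i=1}^j\frac1{2(1+\alpha/i)},
\]
where the constant $\Lambda$ is chosen so that $a(1000)=1$. Since $1+\alpha/i\ge(1+1/i)^\alpha$, we have for $j\ge1$
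\begin{equation}\label{eq:a}
a(j)\le\Lambda\,2^{-j}j^{-\alpha},\qquad\text{and}\qquad a(j)<1\ \Longrightarrow\ j>1/\varepsilon .
\end{equation}
Put $F(x)=e^x-1$ and $G(x)=e^x-1-x$. We will use the inequality
\begin{equation}\label{eq:numeric}
G(x)\le0.32\,xe^x\qquad(x\ge0).
\end{equation}
To check it, expand in power series:
\[
0.32\,xe^x-G(x)=0.32x+\sum_{j\ge2}\frac{0.32j-1}{j!}x^j
\ge x\Bigl(0.32-0.18x-\frac{x^2}{150}+\frac{7x^3}{600}+\frac{x^4}{200}\Bigr).
\]
The bracket is positive for $x\le1$. For $x\ge1$ it is at least $0.32-0.18x+x^3/100$, whose minimum is $0.32-0.12\sqrt6>0$.

Consider a partial coloring of $H$. Each edge with no blue vertex gives a \emph{red threat}, and each edge with no red vertex gives a \emph{blue threat}. We identify a threat with the set of uncolored vertices of its edge. Threats from different edges, or of different colors, are counted separately even if these sets coincide.

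The \emph{weight} of a threat $A$ is $w_A=a(|A|)$. Write $A\sim B$ if $A$ and $B$ have opposite colors and $A\cap B\ne\emptyset$. Define
\[
X_A=\sum_{B\sim A}w_B,\qquad
Z=\sum_{A\text{ red}}w_AX_A=\sum_{B\text{ blue}}w_BX_B,
\]
\[
\Pred=\sum_{A\text{ red}}w_AF(X_A),\qquad
\Pblue=\sum_{B\text{ blue}}w_BF(X_B),\qquad
\Phi=\Pred+\Pblue-Z .
\]
For an uncolored vertex $u$, let $r_u$ and $b_u$ be the total weights of the red and the blue threats containing $u$. Since $F(x)\ge x$,
\begin{equation}\label{eq:order}
r_ub_u\le Z\le\min\{\Pred,\Pblue\}\le\max\{\Pred,\Pblue\}\le\Phi .
\end{equation}

Coloring $u$ red has the following effect. The blue threats containing $u$ disappear. Each red threat $A\ni u$ loses $u$, and its weight is multiplied by $2(1+\alpha/|A|)\le3$. The relation $\sim$ among the remaining threats is unchanged. Write $\Delta_u$ for the resulting change in any quantity, and $\Delta'_u$ for the change when $u$ is colored blue.

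\begin{lemma}\label{lem:cross}
If $r_u\le1$, then $\Delta_u(\Pblue-Z)\le45\,r_u\Phi$. Symmetrically, if $b_u\le1$, then $\Delta'_u(\Pred-Z)\le45\,b_u\Phi$.
\end{lemma}

\begin{proof}
We have $\Pblue-Z=\sum_{B\text{ blue}}w_BG(X_B)$. The terms with $u\in B$ are nonnegative and disappear. For any other $B$, the weight is unchanged and $X=X_B$ increases by some $y$ with $0\le y\le2\min\{r_u,X\}\le2$. Since $F(y)\le ye^y\le2e^2F(X)$, we get
\[
G(X+y)-G(X)\le yF(X+y)=y\bigl(e^yF(X)+F(y)\bigr)\le6e^2r_uF(X).
\]
Multiply by $w_B$, sum over $B$, and use $6e^2<45$ and \eqref{eq:order}.
\end{proof}

\subsection{Extending the coloring}

Call a partial coloring \emph{good} if $\Phi\le\eta$ and no threat is empty.

\begin{lemma}\label{lem:step}
If a good partial coloring has an uncolored vertex, then one more vertex can be colored so that the coloring remains good.
\end{lemma}

\begin{proof}
\textbf{Case 1: some uncolored $u$ has $\max\{r_u,b_u\}\ge1$.}
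By symmetry assume $b_u\ge1$, and color $u$ red. By \eqref{eq:order} we have $r_u\le\eta$. So every red threat $A\ni u$ has $|A|>1/\varepsilon$ by \eqref{eq:a}, and no threat becomes empty.

For such an $A$ we have $X_A\ge b_u\ge1$, and its term in $\Pred$ becomes at most
\[
2(1+\varepsilon)w_AF(X_A-b_u)\le2(1+\varepsilon)e^{-1}w_AF(X_A)\le\tfrac34w_AF(X_A).
\]
Here $F(X_A)\ge1$, and the other terms of $\Pred$ do not increase. Thus $\Delta_u\Pred\le-r_u/4$. Lemma~\ref{lem:cross} now gives $\Delta_u\Phi\le(45\eta-1/4)r_u\le0$.

\medskip
\noindent\textbf{Case 2: $r_u,b_u<1$ for every uncolored $u$.}
Every threat is nonempty, so it has weight less than $1$, and hence size greater than $1/\varepsilon$. No single move can therefore create an empty threat. Put
\[
\lambda_u=e^{(1+\varepsilon)b_u},\qquad\lambda'_u=e^{(1+\varepsilon)r_u},\qquad
\Sigma=\sum_u\bigl(\lambda_u\Delta_u\Phi+\lambda'_u\Delta'_u\Phi\bigr),
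\]
where $u$ runs over the uncolored vertices. It suffices to prove $\Sigma\le0$, since then some move does not increase $\Phi$. Write $\Sigma=\Sigma_1+\Sigma_2+\Sigma_3$, where
\begin{align*}
\Sigma_1&=\sum_u(\lambda_u\Delta_u+\Delta'_u)\Pred+\sum_u(\Delta_u+\lambda'_u\Delta'_u)\Pblue,\\
\Sigma_2&=-\sum_u(\Delta_u+\Delta'_u)Z,\\
\Sigma_3&=\sum_u(\lambda_u-1)\Delta_u(\Pblue-Z)+\sum_u(\lambda'_u-1)\Delta'_u(\Pred-Z).
\end{align*}
For each threat put
\[
Y_A=\sum_{B\sim A}w_B\,|A\cap B|\ \ge X_A .
\]
For red $A$ we have $Y_A=\sum_{u\in A}b_u$, and symmetrically for blue $A$. Hence $\sum_Aw_AY_A=2\sum_ur_ub_u$. Here and below, $\sum_A$ runs over the threats of both colors.

\medskip
\emph{Bounding $\Sigma_1$.} Fix a red threat $A$, and write $X=X_A$ and $Y=Y_A$. We bound its contribution to $\Sigma_1$, divided by $w_A$.

First let $u\notin A$. Put
\[
x_u=\sum_{B\sim A,\ B\ni u}w_B\le b_u,\qquad
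\delta_u=\sum_{B\sim A,\ B\ni u}\frac{2\alpha w_B}{|B|}\le\varepsilon x_u\le\varepsilon .
\]
Coloring $u$ red changes $X$ to $X-x_u$, and coloring it blue changes $X$ to $X+x_u+\delta_u$. Since $\lambda_u\ge e^{x_u+\delta_u}$, the contribution of $u$ is
\[
e^X\bigl(\lambda_u(e^{-x_u}-1)+e^{x_u+\delta_u}-1\bigr)\le e^X(e^{\delta_u}-1)\le(1+\varepsilon)\delta_ue^X .
\]
As $\sum_u\delta_u\le2\alpha X$, the vertices outside $A$ contribute at most
\begin{equation}\label{eq:outside}
2\alpha Xe^X+\varepsilon Ye^X .
\end{equation}

Now let $u\in A$. Coloring $u$ red changes $X$ to $X-b_u$, and coloring it blue removes $A$. So the contribution of $u$ is
\[
\frac{2\alpha}{|A|}\,\lambda_uF(X-b_u)+\Bigl[2\lambda_uF(X-b_u)-(\lambda_u+1)F(X)\Bigr].
\]
In the first term, $\lambda_uF(X-b_u)=e^{\varepsilon b_u}(e^X-e^{b_u})\le(1+2\varepsilon)F(X)$. The square bracket equals
\[
2e^X(e^{\varepsilon b_u}-1)-(\lambda_u-1)(e^X+1)\le4\varepsilon b_ue^X-b_u(e^X+1).
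\]
Sum over $u\in A$ and use $F(X)\le Xe^X\le Ye^X$. The vertices of $A$ contribute at most
\begin{equation}\label{eq:inside}
2\alpha F(X)-Y(e^X+1)+6\varepsilon Ye^X .
\end{equation}
Blue threats are symmetric, so \eqref{eq:outside} and \eqref{eq:inside} give
\begin{equation}\label{eq:S1}
\Sigma_1\le\sum_Aw_A\Bigl(2\alpha\bigl(F(X_A)+X_Ae^{X_A}\bigr)-Y_A-(1-7\varepsilon)Y_Ae^{X_A}\Bigr).
\end{equation}

\emph{Bounding $\Sigma_2$.} The quantity $Z$ is the sum of $w_Aw_B$ over pairs $A\sim B$ with $A$ red and $B$ blue. Apply $\Delta_u+\Delta'_u$ to one such term and divide by $w_Aw_B$. The result is $-2$ for $u\in A\cap B$, it is $2\alpha/|A|$ for $u\in A\setminus B$, it is $2\alpha/|B|$ for $u\in B\setminus A$, and it is $0$ otherwise. The sum of these values over $u$ is
\[
4\alpha-|A\cap B|\Bigl(2+\frac{2\alpha}{|A|}+\frac{2\alpha}{|B|}\Bigr)\ge4\alpha-2(1+\varepsilon)|A\cap B| .
\]
Splitting each pair equally between its two threats gives
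\begin{equation}\label{eq:S2}
\Sigma_2\le\sum_Aw_A\bigl((1+\varepsilon)Y_A-2\alpha X_A\bigr).
\end{equation}

\emph{Bounding $\Sigma_3$.} Since $b_u,r_u<1$ and $e^{1+\varepsilon}<3$, convexity gives $\lambda_u-1\le2b_u$ and $\lambda'_u-1\le2r_u$. By Lemma~\ref{lem:cross},
\begin{equation}\label{eq:S3}
\Sigma_3\le180\,\eta\sum_ur_ub_u=90\,\eta\sum_Aw_AY_A\le\varepsilon\sum_Aw_AY_A .
\end{equation}

Adding \eqref{eq:S1}, \eqref{eq:S2} and \eqref{eq:S3}, and then using \eqref{eq:numeric}, we obtain
\begin{align*}
\Sigma&\le\sum_Aw_A\Bigl(2\alpha\bigl(G(X_A)+X_Ae^{X_A}\bigr)-(1-9\varepsilon)Y_Ae^{X_A}\Bigr)\\
&\le\sum_Aw_Ae^{X_A}\bigl(0.99\,X_A-0.991\,Y_A\bigr)\le0 .\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nonuniform}}

Take $c=10^{-3}/\Lambda$. By \eqref{eq:a}, $W:=\sum_{f\in H}a(|f|)\le10^{-3}$. When no vertex is colored, every edge gives one threat of each color, and $X_A\le W$ for every threat. Hence
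\[
\Phi\le\Pred+\Pblue\le2W(e^W-1)\le\eta ,
\]
so the empty coloring is good. By Lemma~\ref{lem:step} it extends to a good coloring of all the vertices. A monochromatic edge would then give an empty threat, so this coloring is proper.

Finally, if $H$ is not $2$-colorable and all its edges have size at least $n$, then
\[
\sum_{f\in H}2^{-|f|}\ge n^{3/8}\sum_{f\in H}2^{-|f|}|f|^{-3/8}>c\,n^{3/8}.
\]
Thus $q(n)\ge c\,n^{3/8}$. \qed

\end{document}
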